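\documentclass[reqno,10pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\bbQ}{{\mathbb{Q}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cD}{{\mathcal{D}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\cZ}{{\mathcal{Z}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title{An exact formula for the Bernstein constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E_n$ be the error of the best uniform approximation of $|x|$ on $[-1,1]$ by polynomials of degree $n$. We prove that the Bernstein constant $\beta=\lim nE_n=0.280169\ldots$ is the only positive root $L$ of the equation
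\begin{equation}\label{main}
4L=\cfrac{1}{L+\cfrac{a_1}{1+\cfrac{a_2}{L+\cfrac{a_3}{1+\cdots}}}}\,,
\end{equation}
where
$$
a_1=\frac{4\log 2}{\pi},\qquad a_2=\frac{2-\log 2}{\pi}-\frac{\pi}{48\log 2},\quad\dots
$$
All $a_m$ are positive. They are rational expressions in $\pi$ and alternating multiple zeta values, generated by an explicit recursion. The convergents enclose $\beta$ from both sides, and the $m$-th one gives an error less than $0.56^m$.
\end{abstract}

\maketitle

\section{Introduction}

In 1914 S.~N.~Bernstein \cite{Bern} proved that the limit $\beta=\lim_{n\to\infty}2nE_{2n}$ exists and that $0.278<\beta<0.286$. He also raised the following question.

\begin{problem}\label{prob}
Express $\beta$ by means of known transcendental quantities.
\end{problem}

Varga and Carpenter \cite{VC} refuted the guess $\beta=1/(2\sqrt\pi)$ and found about fifty digits of $\beta$ by extrapolation. Bernstein showed that $\beta$ is also the distance on $\bbR$ from $|x|$ to the entire functions of exponential type at most one. Lubinsky \cite{L1,L2} proved that the closest such function is unique, and expanded it in an interpolation series with unknown nodes. Peherstorfer and Yuditskii \cite[Sect.~7]{PY} described the extremal polynomials on $[-1,-a]\cup[a,1]$ by a functional equation. They expressed the hope that its analogue for $a=0$ could be understood through classical constants. Nazarov, Peherstorfer, Volberg and Yuditskii \cite[Appendix~1]{NPVY} wrote this analogue, conjecturally, as
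\begin{equation}\label{npvy}
L\sin\rho(y)\,\sinh\bigl(y+\tilde\rho(y)\bigr)=y,
\end{equation}
where $\tilde\rho$ is the Hilbert transform of $\rho$, and left it unsolved. The $L^1$ and $L^2$ counterparts of $\beta$ have long been known; see the account in \cite{Rev}. For $\beta$ itself, to our knowledge, no exact representation free of unknown nodes, unknown functions or an optimization has been given.

Here we give one. Put
\begin{equation}\label{defT}
b_1(z)=1+2z\sum_{k\ge1}\frac{(-1)^k}{z+k\pi},\qquad
(Tf)(z)=f(z)\cot z-\sum_{k\in\bbZ}\frac{f(|k|\pi)}{z-k\pi}.
\end{equation}
Starting with $b_1$ and $f_1=0$, define for $k\ge2$
\begin{equation}\label{rec}
f_k=\frac12\sum_{i=1}^{k-1}\bigl(b_ib_{k-i}+f_if_{k-i}\bigr),\qquad b_k=Tf_k,
\end{equation}
and let $\mu_k=2(-1)^kf_{k+2}(0)$ for $k\ge 0$. Thus
\begin{equation}\label{first}
\mu_0=1,\qquad \mu_1=\frac{4\log2}{\pi},\qquad
\mu_2=\frac{12\log^22+8\log2}{\pi^2}-\frac1{12}.
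\end{equation}
Finally, let $\Delta_{-2}=\Delta_{-1}=1$ and
\begin{equation}\label{defa}
\Delta_{2k}=\det(\mu_{i+j})_{i,j=0}^k,\quad
\Delta_{2k+1}=\det(\mu_{i+j+1})_{i,j=0}^k,\quad
a_m=\frac{\Delta_m\Delta_{m-3}}{\Delta_{m-1}\Delta_{m-2}}.
\end{equation}
We denote by $\cZ$ the $\bbQ$-algebra generated by $1/\pi$ and the alternating multiple zeta values
$$
\sum_{k_1>\dots>k_r\ge1}\frac{\epsilon_1^{k_1}\cdots\epsilon_r^{k_r}}{k_1^{p_1}\cdots k_r^{p_r}},
\qquad \epsilon_i=\pm1,\quad p_i\in\{1,2,\dots\},\quad (p_1,\epsilon_1)\ne(1,1).
$$
These are the values of multiple polylogarithms at $\pm1$. Note that $\pi=6\zeta(2)/\pi\in\cZ$.

\begin{theorem}\label{thm}
{\rm(a)} Every $\mu_k$ belongs to $\cZ$.

{\rm(b)} The $\mu_k$ are the moments of a probability measure $\sigma$ on $[0,\pi]$ with infinite support. In particular, all $a_m$ are well defined and positive.

{\rm(c)} The Bernstein constant satisfies
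\begin{equation}\label{eqbeta}
4\beta=\int_0^\pi\frac{d\sigma(t)}{\beta+t},
\end{equation}
and it is the only positive root of \eqref{main}.

{\rm(d)} Let $\beta_m$ be the positive root of \eqref{main} with $a_{m+1}$ replaced by $0$. Then
$$
\beta_1<\beta_3<\dots<\beta<\dots<\beta_2<\beta_0,\qquad |\beta-\beta_m|<0.56^m .
$$
\end{theorem}

The equation can also be solved for $\beta$.

\begin{corollary}\label{cor}
Let $d_k\in\cZ$ be the coefficient of $\kappa^{k-1}$ in
$(1-\mu_1\kappa+\mu_2\kappa^2-\cdots)^{-k/2}$. Then
$$
\frac1\beta=\int_0^\infty e^{-x}\sum_{k\ge1}\frac{2^kd_k}{k!}\,x^{k-1}\,dx .
$$
The series is an entire function, and the integral converges absolutely.
\end{corollary}

The nodes of the extremal entire function are obtained in the same way in Sect.~7.

These results answer Problem \ref{prob} by convergent expansions whose terms are classical constants. They do not give a finite expression for $\beta$, and we do not know whether one exists. For comparison, the ``$1/9$'' constant of rational approximation is also known as the root of an explicit transcendental equation \cite{GR}. We treat only $|x|$, and not the other powers $|x|^p$.

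The proof has three steps.
\begin{itemize}
\item[1.] We drop the alternation condition at the origin. The deviation $L=1/\kappa$ then becomes a free parameter. For small $\kappa$ the resulting problem is a perturbation of $-\cos z$, and \eqref{rec} solves it (Sect.~2). The dropped condition reads $\Phi(\kappa)=2$, where $\Phi(\kappa)=\sum f_k(0)\kappa^k$.
\item[2.] The root $\kappa=1/\beta$ is far too large for perturbation theory. We therefore study the same deformation of the Chebyshev polynomial for all complex $\kappa$, and prove that it is described by Nevanlinna functions of $\kappa$ (Sects.~3 and 4). This is the main part of the work.
\item[3.] We let the degree tend to infinity. Then $2\Phi(\kappa)/\kappa^2$ turns out to be a Stieltjes function, so its Taylor coefficients determine it everywhere through a continued fraction (Sects.~5 and 6).
\end{itemize}

Expanding extremal polynomials in an auxiliary parameter is an idea of Bernstein; see the introduction of \cite{Bern}. The function $x-b_1(x)\sin x$ is the known interpolant of $|x|$ at the points $k\pi$ \cite{Rev}. Counting the zeros of the second derivative and using the argument principle in a quadrant is the method of \cite[Sect.~7]{PY} for real polynomials. Part (a) was suggested by the perturbative computations of Marboe and Volin \cite{MV}, and its proof uses the calculus of harmonic sums \cite{Ver,MUW}.

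\section{Special functions}

Let $\cA_m$ be the Banach space of functions holomorphic in $\Re z>-\pi/2$ with finite norm $\sup|z+\pi|^m|f(z)|$. We have
$$
b_1(z)=2\int_0^1\frac{t^{z/\pi}\,dt}{(1+t)^2},\qquad b_1(z)+b_1(-z)=\frac{2z}{\sin z}.
$$
One integration by parts shows that $b_1\in\cA_1$.

\begin{lemma}
The operator $T$ is bounded from $\cA_2$ to $\cA_1$.
\end{lemma}

\begin{proof}
The poles at $k\pi$, $k\ge0$, cancel in \eqref{defT}. Outside the discs $|z-k\pi|<1$ the cotangent is bounded, and
$$
\sum_{k\in\bbZ}\frac1{(1+|k|)^2|z-k\pi|}\le\frac C{1+|z|},
$$
as one sees by splitting the sum at $|k|\pi=|z|/2$. Inside the discs we use the maximum principle.
\end{proof}

By the analytic implicit function theorem, for small $\kappa$ the system
\begin{equation}\label{sys}
2f=f^2+b^2,\qquad b=\kappa b_1+Tf
\end{equation}
has a small solution $(f,b)\in\cA_2\times\cA_1$, holomorphic in $\kappa$. Comparing coefficients gives $f=\sum f_k\kappa^k$ and $b=\sum b_k\kappa^k$. Put
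\begin{equation}\label{defPhi}
\Phi(\kappa)=f(0,\kappa)=\frac{\kappa^2}2\sum_{k\ge0}\mu_k(-\kappa)^k,\qquad
\hat g(z)=-(1-f(z))\cos z-b(z)\sin z .
\end{equation}

\begin{lemma}\label{lhat}
Let $\kappa>0$ be small. Then $\hat g(z)+\kappa z$ is an even real entire function of exponential type at most one, $\hat g(0)=\Phi(\kappa)-1$, and $|\hat g|\le1$ on $[0,\infty)$. The points of $[0,\infty)$ where $|\hat g|=1$ form a sequence $0<\hat x_0<\hat x_1<\cdots$ with
\begin{equation}\label{hatx}
\hat g(\hat x_j)=(-1)^{j+1},\qquad \hat x_j=j\pi+\arcsin b(\hat x_j,\kappa),\qquad |\hat x_j-j\pi|<1 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{defT} and \eqref{sys},
$$
\hat g(z)+\kappa z=-\cos z+\kappa\bigl(z-b_1(z)\sin z\bigr)+\sin z\sum_{k\in\bbZ}\frac{f(|k|\pi)}{z-k\pi}.
$$
Each of the three terms is even and entire. The bound on the type follows from \eqref{defPhi} for $\Re z\ge0$, and then from evenness. Since $(1-f)^2+b^2=1$, we have $\hat g(z)=-\cos(z-\psi(z))$ with $\psi=\arcsin b$. On $[0,\infty)$ the functions $\psi$ and $\psi'$ are real and uniformly $O(\kappa)$, and $\psi(0)=\kappa+O(\kappa^2)>0$. This gives the remaining assertions.
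\end{proof}

If we write $\psi(iy)=\rho(y)-i\tilde\rho(y)$, the reality of $\hat g(z)+\kappa z$ on the imaginary axis becomes equation \eqref{npvy} with $L=1/\kappa$.

\section{Extremal problem}

From now on $n\ge3$ is an \emph{odd} integer. Consider the Chebyshev polynomial
$$
g_0(z)=-\cos\Bigl(2n\arcsin\frac z{2n}\Bigr)=\ell z^{2n}+\cdots,\qquad \ell>0 .
$$
Its nonnegative critical points are $x_j^0=2n\sin\frac{j\pi}{2n}\in[2j,\pi j]$, $0\le j<n$, and $g_0''(0)=1$. We deform it among the complex polynomials
\begin{equation}\label{class}
g(z)=P(z)-\kappa z,\qquad P(z)=\ell z^{2n}+\cdots\ \text{ even}.
\end{equation}

\begin{problem}
Given $\kappa$, find $g$ of the form \eqref{class} and $x=(x_0,\dots,x_{n-1})$ such that
\begin{equation}\label{crit}
g(x_j)=(-1)^{j+1},\qquad g'(x_j)=0,\qquad 0\le j<n .
\end{equation}
\end{problem}

The unknowns are the points $x_j$ and $n$ coefficients of $P$. At a solution, the Jacobian of \eqref{crit} equals
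\begin{equation}\label{jac}
\pm\prod_jg''(x_j)\prod_{i<j}(x_j^2-x_i^2).
\end{equation}
It does not vanish at $(g_0,x^0)$. So near $\kappa=0$ there is a unique solution close to $(g_0,x^0)$. It is an algebraic function of $\kappa$, and it is real for real $\kappa$. For $\kappa\ne0$ the identity $g'(z)+g'(-z)=-2\kappa$ excludes $x_i=-x_j$. Hence \eqref{jac} is then nonzero whenever the $x_j$ are distinct simple zeros of $g'$. Put
$$
\Phi_n(\kappa)=1+g(0),\qquad u(\kappa)=\Phi_n(\kappa)/\kappa,\qquad
\Omega=\bbC\setminus(-\infty,-1/\pi].
$$

We shall use a classical interpolation formula. Let $\Pi(z)=\prod_{i=1}^m(1-z^2/z_i^2)$ with distinct $z_i>0$, and let $q$ be the odd polynomial of degree less than $2m$ with $q(z_i)=1$ for all $i$. Then
\begin{equation}\label{interp}
1-q(z)=\Pi(z)\,\frac{2z}\pi\int_0^\infty\frac{dy}{(y^2+z^2)\Pi(iy)},\qquad z>0 .
\end{equation}
Indeed, $(1-\Pi(z)/\Pi(iy))/(y^2+z^2)$ is an even polynomial in $z$ of degree $2m-2$. Multiplying it by $2z/\pi$ and integrating in $y$ produces $q$.

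\begin{lemma}\label{lfirst}
At $\kappa=0$ we have $0<x_j'(0)\le1$ and $\Phi_n(\kappa)=\kappa^2/2+O(\kappa^3)$.
\end{lemma}

\begin{proof}
By \eqref{crit}, the polynomial $e=\partial_\kappa g|_{\kappa=0}$ vanishes at all $x_j^0$. So $e=-z(1-q)$, where $q$ corresponds to the nodes $x_1^0,\dots,x_{n-1}^0$. For these nodes $g_0'=z\Pi$. Differentiating $g'(x_j)=0$, we get
$$
x_j'(0)=-\frac{e'(x_j^0)}{g_0''(x_j^0)}=\lim_{z\to x_j^0}\frac{1-q(z)}{\Pi(z)} .
$$
This equals $1$ for $j=0$ and lies in $(0,1)$ for $j\geq 1$, by \eqref{interp}. Finally, $\Phi_n=g(0)-g(x_0)=x_0^2/2+O(\kappa^3)$.
\end{proof}

\begin{theorem}\label{tpick}
The solution of \eqref{crit} extends holomorphically to $\kappa\in\Omega$. The functions $x_0,\dots,x_{n-1}$ and $u$ map the upper half-plane into itself. For real $\kappa>-1/\pi$ the solution is real, and the zeros $\pm y_1,\dots,\pm y_{n-1}$ of $g''$ satisfy
\begin{equation}\label{lace}
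-y_1<x_0<y_1<x_1<\dots<y_{n-1}<x_{n-1}.
\end{equation}
For $\kappa>0$, with $\Pi(z)=\prod_{j=0}^{n-1}(1-z^2/x_j^2)$,
\begin{equation}\label{star}
\Phi_n'(\kappa)=\frac2\pi\int_0^\infty\frac{dy}{\Pi(iy)}\le x_0,\qquad
x_0\prod_{j=1}^{n-1}\Bigl(\frac{x_j}{x_j^0}\Bigr)^2\le\kappa .
\end{equation}
\end{theorem}

The proof occupies the next section.

\section{Complex values of the parameter}

The polynomial $g$ has $2n-1$ critical points, and we have to keep $x_0,\dots,x_{n-1}$ away from the other $n-1$. In this section $Q_1$ and $Q_2$ are the open first and second quadrants. We write $g=r+ih$, where $r$ and $h$ are real polynomials.

\subsection{Spiral polynomials}
Call a polynomial \eqref{class} \emph{spiral} if $\Im\kappa>0$ and there are points $0<\eta_1<\dots<\eta_{n-1}$ such that $(-1)^{j+1}g'(\eta_j)$ is real and positive for each $j$.

The polynomial $h'$ contains only the $n$ powers $1,z,z^3,\dots,z^{2n-3}$, and $h'(0)=-\Im\kappa<0$. By Descartes' rule, the $\eta_j$ are all its positive zeros, and they are simple. Therefore
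\begin{equation}\label{hsign}
(-1)^{j+1}h''(\eta_j)>0,
\end{equation}
and $h$ has degree $2n-2$ and a negative leading coefficient. It also follows that the spiral polynomials form an open set.

\begin{lemma}\label{lHB}
If $g$ is spiral, then $g''(z)=C\prod_{k=1}^{n-1}(t_k-z^2)$ with $C>0$ and $\Im t_k>0$. Thus on $\overline{Q_2}$ the function $g''$ has no zeros, and its argument has the positive continuous branch
$$
\Theta(z)=\sum_k\arg(t_k-z^2),\qquad 0<\arg(t_k-z^2)<\pi .
$$
Moreover, $\Theta(0)<\pi$, and $\Theta(iy)$ decreases to $0$ as $y$ goes from $0$ to $\infty$.
\end{lemma}

\begin{proof}
Write $r''(z)=R(z^2)$ and $h''(z)=H(z^2)$. By Rolle's theorem, all $n-2$ zeros of $H$ are positive and simple.

Let $t$ be real. The polynomial $r'+th'$ alternates in sign at $\eta_1,\dots,\eta_{n-1},+\infty$. So it has $n-1$ positive zeros, and $R+tH$ changes sign at least $n-2$ times. Since $R+tH$ has degree $n-1$, all its zeros are real and simple. It follows that $R$ and $H$ have no common zero, because such a zero would be multiple for a suitable $t$. It also follows that $R/H$ takes no real values off the real axis.

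As $R(\tau)/H(\tau)\sim-c\tau$ at infinity with $c>0$, the equation $R/H=-i$ has roots only in the upper half-plane. These roots are the $t_k$. We have $C>0$ because $n$ is odd.

When $\tau$ runs over $\bbR$, the sum $\sum\arg(t_k-\tau)$ increases from $0$ to $(n-1)\pi$. It takes the value $\pi$ at a zero of $H$, hence at a positive point. This proves the last statement.
\end{proof}

Consider the curve $w(y)=P'(iy)$, $y\ge0$. It starts at $0$, and $\arg w'(y)=\pi/2+\Theta(iy)$. So the polynomial $\Re w(y)$ strictly decreases to $-\infty$. Since $\frac d{dy}\Im g(iy)=\Re w(y)-\Re\kappa$, we see that
\begin{equation}\label{concave}
\Im g(iy)\ \text{ is strictly concave for } y\ge0 .
\end{equation}
Let $y_0\ge0$ be the last zero of $\Im w$. Then $\Im w\le0$ on $[0,y_0]$. On $(y_0,\infty)$ we have $\Theta(iy)<\pi/2$, and $\Im w$ increases from $0$ to $\infty$. Put
$$
\cC=\{w(y):y>y_0\},\qquad \cD=\{c-s: c\in\cC,\ s>0\}\subset Q_2 .
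$$
Thus $\cC$ rises to the left, and $\cD$ is the part of the upper half-plane to the left of $\cC$, or equivalently below $\cC$.

\begin{lemma}\label{lchi}
There is a branch $\chi$ of the inverse of $P'$, continuous on $\cC\cup\cD$ and holomorphic in $\cD$, such that $\chi(w(y))=iy$ and $\chi(\cD)\subset Q_2$.
\end{lemma}

\begin{proof}
Fix $y>y_0$ and solve $P'(z(s))=w(y)-s$, $z(0)=iy$, for $s\ge0$. While $z(s)\in\overline{Q_2}$, the solution can be continued, and $\arg z'(s)=\pi-\Theta(z(s))$. This simple arc enters $Q_2$. It cannot return to $i[0,\infty)$, because $\Im w$ takes each positive value once.

Suppose that it first leaves $Q_2$ at a point $-x<0$. Together with $[-x,0]$ and $[0,iy]$ it then forms a positively oriented Jordan curve. The tangent turns by $\pi/2$ at $0$, by $\pi/2-\Theta(iy)$ at $iy$, by $\Theta(iy)-\Theta(-x)$ along the arc, and by at most $\pi$ at $-x$. The total is at most $2\pi-\Theta(-x)<2\pi$, which contradicts the theorem on turning tangents.

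So the arc stays in $Q_2$, and we put $\chi(w(y)-s)=z(s)$. This function is continuous, hence holomorphic in $\cD$.
\end{proof}

Let $X(g)$ consist of the zeros of $g'=P'-\kappa$ in $Q_1$, counted with multiplicity, together with the simple zero $\chi(\kappa)$ if $\kappa\in\cC\cup\cD$.

\begin{lemma}\label{lX}
For spiral $g$, the multiset $X(g)$ has exactly $n$ points and depends continuously on $g$. It contains all zeros of $g'$ in $\overline{Q_1}$.
\end{lemma}

\begin{proof}
On $i[0,\infty)$ the function $\Im g'$ vanishes at just one point $iy_*$. It is negative below this point and positive above it. The real number $\delta=g'(iy_*)$ is zero exactly when $\kappa\in\cC$, and positive exactly when $\kappa\in\cD$. There are no zeros of $g'$ on $[0,\infty)$. This proves the last assertion.

Let $\delta\ne0$, and follow $\arg g'$ around a large quarter-disc. At the origin it is $\arg\kappa-\pi\in(-\pi,0)$. It equals $(j-1)\pi$ at $\eta_j$ and tends to $(n-1)\pi$ along the real axis. After the circular arc it is close to $2(n-1)\pi+\pi/2$. On the way down it becomes $2(n-1)\pi+\pi$ at $iy_*$ if $\delta<0$, and $2(n-1)\pi$ if $\delta>0$. So $g'$ has $n$ zeros in $Q_1$ in the first case and $n-1$ in the second. In both cases $X(g)$ has $n$ points and is continuous.

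Near a polynomial with $\delta=0$, exactly one zero of $g'$ is close to $\partial Q_1$. It equals $iy_*-\delta/g''(iy_*)+O(\delta^2)$, where $\Re g''(iy_*)>0$. It lies in $Q_1$ if $\delta<0$, and it is $\chi(\kappa)$ if $\delta\ge0$. So it always belongs to $X(g)$, and the lemma holds for $\delta=0$ as well.
\end{proof}

\begin{lemma}\label{lineq}
Let $g$ be spiral, $\kappa\in\cC\cup\cD$ and $x_*=\chi(\kappa)$. Then
\begin{equation}\label{ia}
\Im g(0)<\Im g(x_*).
\end{equation}
If $\kappa\in\cD$, then also
\begin{equation}\label{ib}
\Im g(x_*)<\max_{y\ge0}\Im g(iy),
\end{equation}
\begin{equation}\label{ic}
\Im\frac{g(0)-g(x_*)}{\kappa}>0 .
\end{equation}
\end{lemma}

\begin{proof}
We use the Legendre transform $\cL(c)=c\chi(c)-P(\chi(c))+P(0)$. It satisfies
\begin{equation}\label{leg}
\cL'=\chi,\qquad \cL(\kappa)=g(0)-g(x_*),\qquad \cL(w(y))=i\int_0^y\bigl(w(y)-w(s)\bigr)\,ds .
\end{equation}
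Since $\chi(\cD)\subset Q_2$, the function $\Im\cL$ strictly decreases when we move in $\cD$ to the left or upwards. On $\cC$ it is negative, because $\Re w$ decreases. This gives \eqref{ia}.

Let $\kappa\in\cD$, and let $w(y)$ be the point of $\cC$ directly above $\kappa$. Then
$$
\Im\bigl(g(0)-g(iy)\bigr)=\Im\cL(w(y))<\Im\cL(\kappa),
$$
which gives \eqref{ib}.

For \eqref{ic}, take the least $v_0\ge0$ such that $v\kappa\in\cD$ for $v_0<v\le1$. On this interval $\Im(\cL(v\kappa)/\kappa)$ has the positive derivative $\Im\chi(v\kappa)$. It remains to show that its limit at $v_0$ is nonnegative.

If $v_0=0$, then $0\in\overline\cD$, so $y_0=0$. Near the origin $\chi$ is then the local inverse of $P'$ with $\chi(0)=0$, and the limit is zero. If $v_0>0$, then $v_0\kappa=w(y)\in\cC$. By \eqref{leg} the limit is
$$
\int_0^y\bigl(v_0-\Re(w(s)/\kappa)\bigr)\,ds .
$$
The derivative of $\Re(w(s)/\kappa)$ has the sign of $\arg\kappa-\Theta(is)$, which is an increasing function. So $\Re(w(s)/\kappa)$ attains its maximum on $[0,y]$ at an endpoint. The endpoint values are $0$ and $v_0$, so the integrand is nonnegative.
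\end{proof}

\subsection{Admissible solutions}
Call a solution $(g,x)$ of \eqref{crit} \emph{admissible} if it has the following three properties.
\begin{itemize}
\item[(i)] The polynomial $g$ is spiral.
\item[(ii)] The $x_j$ are distinct, and $X(g)=\{x_0,\dots,x_{n-1}\}$. In particular, they are simple zeros of $g'$, and $\Im x_j>0$.
\item[(iii)] For $1\le j<n$ there is an analytic arc $z_j(s)$, $s_j\le s<\infty$, with $s_j<0$, such that
$$
g(z_j(s))=(-1)^{j+1}(1+s^2),\qquad z_j(0)=x_j,\qquad \lim_{s\to\infty}\arg z_j(s)=\frac{(n-j)\pi}{2n}.
$$
It starts at a real point $\xi_j\in(\eta_j,\eta_{j+1})$, where $\eta_n=\infty$, and lies in $Q_1$ for $s>s_j$.
\end{itemize}

\begin{lemma}\label{ladm}
Let $(g,x)$ be admissible.

{\rm(a)} The number $u=(1+g(0))/\kappa$ has positive imaginary part.

{\rm(b)} If $h(0)>0$, then $h$ has a zero $\xi_0\in(0,\eta_1)$, and $g(\xi_0)\le-1$.
\end{lemma}

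\begin{proof}
(a) Suppose that $x_j\in Q_2$ for an even $j$. Then $\kappa\in\cD$ and $x_j=\chi(\kappa)$, so \eqref{ic} applies.

Otherwise $g+1$ has $(n+1)/2$ double zeros $x_j$ in the sector $0<\arg z\le\pi/2$. The polynomial $s^n(1+P(s^{-1/2}))/\kappa=us^n+\cdots$ then interpolates $s^{n-1/2}$ at $n+1$ nodes, namely at the points $x_j^{-2}$, each taken twice. These nodes lie in the convex set $\{s\neq 0:-\pi\le\arg s<0\}$. So $u$ is the $n$-th divided difference of $s^{n-1/2}$. By the Hermite--Genocchi formula, it is a positive multiple of an average of $s^{-1/2}$ over the convex hull of the nodes. There $\Im s^{-1/2}>0$.

(b) Since $h(\eta_1)<h(\xi_1)=0$, the zero $\xi_0$ exists, and $h$ decreases through it. By \eqref{ia} we have $\kappa\notin\cC\cup\cD$, so all $x_j$ lie in $Q_1$. Hence $g-c$ has at least $n+1$ zeros in $Q_1$ for real $c$ near $-1$.

On the boundary of a large quarter-disc, $\Im g$ has at most $n$ zeros on the real side. It has at most one on the imaginary side, by \eqref{concave}. It has at most $n+1$ on the arc, where $\arg g$ increases monotonically by $n\pi+o(1)$. So the image of the boundary crosses $\bbR$ downwards at most $n+1$ times. Take $c$ off this image. The image winds at least $n+1$ times around $c$, so all its downward crossings lie to the left of $c$. Thus $g(\xi_0)<c$, and we let $c\to-1$.
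\end{proof}

\begin{lemma}\label{lopen}
Admissibility is an open condition on solutions of \eqref{crit}. The solution near $(g_0,x^0)$ is admissible for $\kappa=\varepsilon e^{i\pi/4}$ with small $\varepsilon>0$.
\end{lemma}

\begin{proof}
Conditions (i) and (ii) are open by Lemma \ref{lX}. In $\overline{Q_1}$ the only critical values of $g$ are $\pm1$. So the only critical point on the arc $z_j$ is the simple one $x_j$, and the value there is fixed by \eqref{crit}. Hence the arc, slightly prolonged beyond $\xi_j$, moves continuously with the solution. For large $s$ it stays in a narrow sector inside $Q_1$. It meets $\bbR$ transversally, since $h'(\xi_j)\ne0$. So (iii) is open.

Let $\kappa=\varepsilon e^{i\pi/4}$ and $\varepsilon\to0$. Then $r\to g_0$ and $h/\Im\kappa\to e$, where $e$ is the polynomial from the proof of Lemma \ref{lfirst}. By the rules of Rolle and Descartes, $e'$ has one simple zero in each interval $(x_{j-1}^0,x_j^0)$. There $(-1)^{j+1}g_0'>0$, which gives (i). All $x_j$ lie in $Q_1$ by Lemma \ref{lfirst}, which gives (ii). The arcs in (iii) are perturbations of the hyperbolas $2n\sin\frac{j\pi+i\gamma}{2n}$, $\gamma\in\bbR$, which cross $\bbR$ orthogonally at $x_j^0$. We have $s_j<0$ because $\Im x_j>0$.
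\end{proof}

\begin{lemma}\label{lclosed}
If admissible solutions $(g_\nu,x^\nu)$ converge to $(g,x)$, and $\Im\kappa>0$ for the limit, then $(g,x)$ is admissible.
\end{lemma}

\begin{proof}
The points $\xi_{n-1}^\nu$ are bounded, because $r_\nu(\xi_{n-1}^\nu)<0$ and $r_\nu$ has the fixed leading coefficient $\ell>0$. Passing to a subsequence, we obtain limits
$$
0<\eta_1\le\xi_1\le\eta_2\le\dots\le\eta_{n-1}\le\xi_{n-1},\qquad h'(\eta_j)=0,\qquad(-1)^{j+1}g(\xi_j)\ge1 .
$$
Here $\eta_1>0$ because $h'(0)<0$. The $\xi_j$ are distinct zeros of $h$. The nonconstant polynomial $h$ is monotone between consecutive points of this list, and it decreases on $[0,\eta_1]$.

\emph{Step 1: $h(\eta_j)\ne0$ for all $j$.} For $j\ge2$, the equality $h(\eta_j)=0$ would force $h=0$ on $[\xi_{j-1},\xi_j]$. Suppose that $h(\eta_1)=0$. Then $\eta_1=\xi_1$ and $h>0$ on $[0,\xi_1)$. So Lemma \ref{ladm}(b) applies to $g_\nu$ for large $\nu$, and $\xi_0^\nu\to\xi_1$. This gives $g(\xi_1)\le-1$, a contradiction.

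Consequently, the $\eta_j$ are distinct. By Descartes' rule they are all the positive zeros of $h'$, and \eqref{hsign} holds. In particular, $h$ has no multiple positive zero.

\emph{Step 2: property {\rm(i)}.} We know that $(-1)^{j+1}g'(\eta_j)\ge0$. Suppose that $g'(\eta_j)=0$. Then $g_\nu'$ has a zero
$$
\eta_j^\nu-(1+o(1))\,g_\nu'(\eta_j^\nu)/g''(\eta_j).
$$
Since $g_\nu'(\eta_j^\nu)h''(\eta_j)>0$, this zero lies in $Q_1$, so it is one of the $x_k^\nu$. Hence $g(\eta_j)=\pm1$, contrary to Step 1.

\emph{Step 3: property {\rm(ii)}.} By Lemma \ref{lX}, $X(g)=\{x_0,\dots,x_{n-1}\}$ as multisets. Suppose that exactly $m$ of these points coincide, and let $c$ be the value of $g$ there. Then $g-c$ has a zero of order exactly $m+1$, while $g_\nu-c$ has at least $2m$ zeros close to it. So $m=1$.

\emph{Step 4: property {\rm(iii)}.} By continuity of the roots of a polynomial, the arcs $z_j^\nu$ converge along a subsequence to an arc $z_j$ in $\overline{Q_1}$. It starts at $\xi_j$, satisfies the same equation and has the same direction at infinity. By (ii), its only critical point is the simple one $x_j$, so it is a regular analytic arc. We have $s_j<0$ because $\Im x_j>0$.

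Suppose that $z_j(s)\in\partial Q_1$ for some $s>s_j$. A regular arc in $\overline{Q_1}$ cannot pass through the corner, so it is tangent to one of the two sides. Tangency to the real side would give a multiple positive zero of $h$. Thus the arc is tangent to the imaginary axis at a point $iy$, $y>0$.

If $s=0$, then $g''(iy)z_j'(0)^2=\pm2$. So $g''(iy)$ is real, which contradicts $0<\Theta(iy)<\pi$.

If $s\ne0$, then $\Im g(iy)=0$, $\Re g'(iy)=0$ and $\Im g'(iy)\ne0$. By \eqref{concave}, the maximum of $\Im g$ on $i[0,\infty)$ is $0$, and it is attained only at $iy$. The derivative of $\Im g$ at $iy$ in the direction of the positive real axis is $\Im g'(iy)$. It must be positive, since otherwise $\Im g<0$ at all other nearby points of $\overline{Q_1}$. So $w(y)=\kappa+g'(iy)$ lies directly above $\kappa$, and $\kappa\in\cD$. But $g(\chi(\kappa))=\pm1$ by (ii), and \eqref{ib} reads $0<0$.

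Hence $z_j(s)\in Q_1$ for all $s>s_j$.
\end{proof}

\subsection{Proof of Theorem \ref{tpick}}
\emph{The upper half-plane.} Let $\cM$ be the compact Riemann surface of the algebraic germ $\kappa\mapsto(g,x)$. Let $\cM_+$ be the component of the set $\{\Im\kappa>0\}$ on $\cM$ that is adjacent to the initial point. It remains connected when we remove the finitely many poles of $(g,x)$. By Lemmas \ref{lopen} and \ref{lclosed}, the solution is admissible at all remaining points.

Near a removed point, the $x_j$, the function $u$ and the roots $t_k$ of Lemma \ref{lHB} are given by Puiseux series, all of whose values lie in the upper half-plane. Such a series contains no negative powers. So $x$, $g(0)$ and $g''$ are bounded, and in fact there are no poles on $\cM_+$.

By (ii), the Jacobian \eqref{jac} does not vanish on $\cM_+$. Hence $\kappa$ is a proper unramified map of $\cM_+$ onto the upper half-plane, and therefore a bijection. Thus the solution is holomorphic for $\Im\kappa>0$, with $\Im x_j>0$ and $\Im u>0$. By symmetry it is also holomorphic for $\Im\kappa<0$.

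\emph{The real axis.} Let $J\ni0$ be the largest open interval along which the solution continues analytically, is real and satisfies \eqref{lace}. The $x_j$ increase on $J$, because they map the upper half-plane into itself.

Let $\kappa\in J$, $\kappa>0$, and let $I=\frac2\pi\int_0^\infty dy/\Pi(iy)$ with $\Pi$ as in \eqref{star}. Apply \eqref{interp} to $q=P'/\kappa$ and let $z\to\infty$. We see that the leading terms cancel in the even polynomial $zP'/\kappa+I\,\Pi$. So it has degree at most $2n-2$, and it equals $x_j$ at each $x_j$. By \eqref{crit}, $\partial_\kappa P$ has the same properties. The two polynomials therefore coincide, and $\Phi_n'=I$. Since $2n\ell\prod_{j\ge1}(x_j^0)^2=g_0''(0)=1$, the cancellation means that
$$
\kappa I=x_0^2\prod_{j\ge1}(x_j/x_j^0)^2 .
$$
Also $I\le x_0$, because $\Pi(iy)\ge1+y^2/x_0^2$. This proves \eqref{star} on $J$.

Let $\kappa_*$ be a finite endpoint of $J$. As $\kappa\to\kappa_*$, the points \eqref{lace} stay bounded. For $\kappa_*>0$ this follows from \eqref{star}, and for $\kappa_*<0$ from $x_{n-1}\le x_{n-1}^0$. So the algebraic function $(g,x)$ has a finite limit, for which \eqref{lace} holds with weak inequalities.

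In the limit the $x_j$ remain distinct, since the values $g(x_j)$ alternate. Rolle's theorem gives a zero of $g''$ in each $(x_{j-1},x_j)$. These $n-1$ zeros exceed $-y_1$, so they are $y_1,\dots,y_{n-1}$. If also $x_0>-y_1$, then \eqref{jac} is nonzero and $J$ is not maximal. Hence $x_0=-y_1<0$, and so $\kappa_*<0$. Now
$$
g(y_1)-g(x_0)=2|\kappa_*|y_1,\qquad g'(y_1)=2|\kappa_*|-g'(x_0)=2|\kappa_*|,
$$
and $g'$ decreases on $[y_1,x_1]$. Therefore
$$
2=g(x_1)-g(x_0)\le2|\kappa_*|x_1\le2|\kappa_*|x_1^0\le2\pi|\kappa_*| .
$$
Thus $J\supset(-1/\pi,\infty)$. \qed

\section{Asymptotics}

Let $\varphi$ be holomorphic in $\Omega$, real on $\Omega\cap\bbR$, and let it map the upper half-plane into itself. The Nevanlinna representation, applied to $\varphi(0)-\varphi(1/L)$ as a function of $L$, gives
\begin{equation}\label{nev}
\varphi(\kappa)=\varphi(0)+\varphi'(0)\int_0^\pi\frac{\kappa\,d\sigma_\varphi(t)}{1+\kappa t}
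\end{equation}
with a probability measure $\sigma_\varphi$. From now on we write $g_n$, $P_n$, $x_{j,n}$ for the solution in degree $2n$. Theorem \ref{tpick} and Lemma \ref{lfirst} give probability measures $\sigma_n$ such that, for $\kappa>0$,
\begin{equation}\label{repn}
\Phi_n(\kappa)=\frac{\kappa^2}2\int_0^\pi\frac{d\sigma_n(t)}{1+\kappa t},\qquad
x_{j,n}^0\le x_{j,n}\le x_{j,n}^0+\kappa,\qquad x_{0,n}\ge\frac\kappa{1+\pi\kappa}.
\end{equation}
By \eqref{lace}, the $x_{j,n}$ are the only positive zeros of $g_n'$. Put $R_n=x_{n-1,n}^0=2n\cos\frac\pi{2n}$. Then
\begin{equation}\label{bound}
|g_n(x)|\le1\quad\text{for } x_{0,n}\le x\le R_n,\quad\text{and for } 0\le x\le R_n\ \text{ if }\ \Phi_n(\kappa)\le2 .
\end{equation}

The function $\Phi_n$ increases for $\kappa>0$. By \eqref{repn}, the equation $\Phi_n(\kappa_n)=2$ has exactly one positive root, and $2\le\kappa_n\le13$.

\begin{lemma}\label{lkappa}
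We have $\kappa_n\to1/\beta$.
\end{lemma}

\begin{proof}
Let $\kappa=\kappa_n$, and let $B>x_{n-1,n}$ be the point where $g_n(B)=1$. On $[-B,B]$ the function $P_n(x)/\kappa_n-|x|$ attains its maximum modulus $1/\kappa_n$ with alternating signs at the $2n+3$ points $0$, $\pm x_{j,n}$, $\pm B$. By Chebyshev's theorem and homogeneity, $BE_{2n}=1/\kappa_n$.

We have $B\ge R_n$. On the other hand, the extremal property of the Chebyshev polynomial gives
$$
(B/2n)^{2n}\le\max_{[-B,B]}|P_n|\le1+13B .
$$
So $B/2n\to1$, and $1/\kappa_n\to\lim2nE_{2n}=\beta$.
\end{proof}

The next two lemmas are of a standard kind.

\begin{lemma}\label{lnormal}
Fix $A,M>0$. Let $p_n$ be even polynomials of degree at most $2n$ with $|p_n(x)|\le Mx$ on $[A,R_n]$. Then, as $n\to\infty$, they form a normal family, and every limit has exponential type at most one.
\end{lemma}

\begin{proof}
The polynomials $q_n=(p_n-p_n(A))/(z^2-A^2)$ are bounded by $M/A$ on $[2A,R_n]$. Chebyshev's inequality in the variable $z^2$ bounds them on $[0,2A]$ by $\frac MA\bigl(\frac{R_n+2A}{R_n-2A}\bigr)^n=O(1)$. The Bernstein--Walsh inequality on $[-R_n,R_n]$ now gives $|q_n(z)|\le Ce^{2n|z|/R_n}$.
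\end{proof}

\begin{lemma}\label{luniq}
Let $D$ be an even real entire function of exponential type at most one, bounded on $\bbR$. Let $0<x_0<x_1<\cdots$ with $x_j\le j\pi+1$. If $D(0)\le0$ and $(-1)^jD(x_j)\ge0$ for all $j$, then $D\equiv0$.
\end{lemma}

\begin{proof}
Suppose that $D\not\equiv0$. By the sign conditions, $D$ has at least $2j+2$ zeros in $[-x_j,x_j]$, counted with multiplicity. By the formulas of Jensen and Stirling, the mean of $\log|D|$ over $|z|=r$ is at least
$$
2\sum_{j\ge0}\log^+\frac r{j\pi+1}-O(1)=\frac{2r}\pi+\Bigl(1-\frac2\pi\Bigr)\log r-O(1).
$$
But $|D(z)|\le Ce^{|\Im z|}$, so this mean is at most $2r/\pi+O(1)$.
\end{proof}

\begin{theorem}\label{tlim}
The function $\Phi$ extends holomorphically to $\Omega$, and $\Phi_n\to\Phi$ locally uniformly there. There is a probability measure $\sigma$ such that
\begin{equation}\label{rep}
\Phi(\kappa)=\frac{\kappa^2}2\int_0^\pi\frac{d\sigma(t)}{1+\kappa t}.
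\end{equation}
Moreover, $\Phi(1/\beta)=2$.
\end{theorem}

\begin{proof}
Fix $\kappa\in(0,1)$ so small that Lemma \ref{lhat} holds. By \eqref{bound} and Lemma \ref{lnormal}, the $g_n$ form a normal family. Let $g$ be a limit function. Then $g+\kappa z$ is even and of type at most one, and $|g|\le1$ on $[0,\infty)$. By \eqref{repn}, we have $g(x_j)=(-1)^{j+1}$ at some positive points $x_j\in[j\pi,j\pi+1]$.

The difference $g-\hat g$ is even and bounded on $\bbR$. If $g(0)\le\hat g(0)$, apply Lemma \ref{luniq} to $g-\hat g$ and the points $\hat x_j$. Otherwise apply it to $\hat g-g$ and the points $x_j$. In both cases $g=\hat g$.

So $\Phi_n(\kappa)\to\Phi(\kappa)$ for all small $\kappa>0$. Every weak limit of the $\sigma_n$ therefore satisfies \eqref{rep} for these $\kappa$, and so has the moments $\mu_k$. Hence the $\sigma_n$ converge weakly to a measure $\sigma$, and the $\Phi_n$ converge in $\Omega$. The last assertion follows from Lemma \ref{lkappa}.
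\end{proof}

\section{The constant}

\begin{proof}[Proof of Theorem \ref{thm}]
Part (a) is proved in Appendix 1.

(b) By \eqref{defPhi} and \eqref{rep}, the $\mu_k$ are the moments of $\sigma$. Suppose that $\sigma$ has finite support, so that $\Phi$ is rational. Since $x_{1,n}>x_{0,n}$ and $x_{1,n}^0\le\pi$, the second inequality in \eqref{star} gives $x_{0,n}^3\le\pi^2\kappa$. The first then gives $0\le\Phi'(\kappa)\le(\pi^2\kappa)^{1/3}$. Being rational, $\Phi'$ is therefore bounded as $\kappa\to+\infty$.

Let $\kappa\to\infty$ along a sequence, and let $n\to\infty$ so fast that $\Phi_n'(\kappa)$ stays bounded. We have $x_{j,n}\ge\max(x_{0,n},2j)$. If $x_{0,n}\to\infty$ along a subsequence, then $\Pi(iy)\to1$ for every $y$, and the integral in \eqref{star} tends to infinity. So $x_{0,n}\le A$ for some $A$. By \eqref{bound}, $|P_n(x)/\kappa-x|\le1/\kappa$ on $[A,R_n]$. Lemma \ref{lnormal} now yields an even entire function that equals $x$ on $[A,\infty)$, which is impossible.

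(c) Put $G(L)=\int_0^\pi d\sigma(t)/(L+t)$. The equality $\Phi(1/\beta)=2$ is \eqref{eqbeta}. The function $4L-G(L)$ increases for $L>0$, so it has no other positive zero.

We now use the classical theory of Stieltjes; see \cite{Wall}. For a probability measure on $[0,\pi]$ with infinite support, the numbers \eqref{defa} are positive, and the continued fraction in \eqref{main} converges to $G(L)$ for $L>0$. Let $G_m$ be its convergent ending with $a_m$, with $G_0=1/L$. Then
$$
G_1<G_3<\dots<G<\dots<G_2<G_0\qquad(L>0).
$$
Moreover, $G_m(L)=\int d\sigma^{(m)}(t)/(L+t)$, where $\sigma^{(m)}$ is a probability measure on $[0,\pi]$ with the moments $\mu_0,\dots,\mu_m$ (a Gauss or Gauss--Radau quadrature for $\sigma$). This proves (c) and the ordering in (d).

(d) By Chebyshev's formula \cite[Ch.~II]{Akh}, the distance on $[0,\pi]$ from $1/(\beta+t)$ to the polynomials of degree $m$ is
$$
\frac{\pi q^m}{2\beta(\beta+\pi)},\qquad q=\frac{\sqrt{\beta+\pi}-\sqrt\beta}{\sqrt{\beta+\pi}+\sqrt\beta}.
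$$
The difference $|G_m(\beta)-G(\beta)|$ is at most twice this distance. The derivative of $4L-G_m(L)$ exceeds $4$. Using $\beta>0.278$, we get
$$
|\beta-\beta_m|\le\frac{\pi q^m}{4\beta(\beta+\pi)}<0.56^m . \qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Removing the first level of the continued fraction, we have
$$
W(L):=\frac1{LG(L)}=1+a_1\int\frac{d\tilde\sigma(t)}{L+t},
$$
where $\tilde\sigma$ is a probability measure with compact support in $[0,\infty)$. Put $s(L)=2L\sqrt{W(L)}$ for $\Re L\ge0$. Then $s(\beta)=1$ by \eqref{eqbeta}. Also $s(L)\to0$ as $L\to0$, and $s(L)\sim2L$ at infinity.

For $L=iy$ we have $\Re W\ge1$ and $|\Im W|\le a_1/|y|$. Hence $|\Im\sqrt W|\le a_1/(2|y|)$ and $|\Re s|\le a_1$. By the argument principle, each value $s$ with $\Re s>a_1$ is taken exactly once in $\Re L>0$.

So $1/L(s)$ is holomorphic for $\Re s>a_1$, and also near infinity. With $\kappa=1/L$ we have $1/s=\frac\kappa2\bigl(\sum\mu_k(-\kappa)^k\bigr)^{1/2}$, and Lagrange's formula gives
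$$
\frac1{L(s)}=\sum_{k\ge1}\frac{2^kd_k}k\,s^{-k}.
$$
This is the Borel transform of the entire function $\sum 2^kd_kx^{k-1}/k!$. By P\'olya's theorem \cite[Ch.~5]{Boas}, the Laplace integral of that function converges absolutely to $1/L(s)$ for $s>a_1$. Since $a_1=\frac4\pi\log2<1$, we may take $s=1$.
\end{proof}

\section{The extremal entire function}

\begin{theorem}
Each root $\hat x_j(\kappa)=j\pi+O(\kappa)$ of \eqref{hatx} has Taylor coefficients in $\cZ$. It extends to $\Omega$ in the form \eqref{nev}, so these coefficients determine it through a Stieltjes continued fraction. Put
$$
X_j=\hat x_j(1/\beta),\qquad \Pi(z)=\prod_{j\ge0}(1-z^2/X_j^2).
$$
Then the entire function $F$ of type at most one that is closest to $|x|$ on $\bbR$ satisfies $F(0)=\beta$, $F(X_j)-X_j=(-1)^{j+1}\beta$, and
$$
F'(x)=1-\Pi(x)\,\frac{2x}\pi\int_0^\infty\frac{dy}{(x^2+y^2)\Pi(iy)},\qquad x>0 .
$$
\end{theorem}

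\begin{proof}
In Appendix 1 we show that the Taylor coefficients of every $b_k$ at $j\pi$ lie in $\cZ$. By \eqref{hatx}, so do those of $\hat x_j$.

The proof of Theorem \ref{tlim} shows that $x_{j,n}(\kappa)\to\hat x_j(\kappa)$ for small $\kappa>0$. By \eqref{nev} and Lemma \ref{lfirst}, the convergence extends locally uniformly to $\Omega$, and the limit has the form \eqref{nev}. In particular, $x_{j,n}(\kappa_n)\to X_j$.

By Lemma \ref{lnormal}, the polynomials $P_n/\kappa_n$, taken at $\kappa=\kappa_n$, have a limit function $F$ of type at most one. It satisfies $|F(x)-|x||\le\beta$ on $\bbR$, so it is the extremal function, which is unique by \cite{L1}. It remains to pass to the limit in \eqref{crit} and \eqref{interp}. The bounds $x_{j,n}\ge2j$ and $\Pi(iy)\ge1$ justify this.
\end{proof}

\section{Appendix 1}

Here we prove Theorem \ref{thm}(a). For a word $w$ in the letters $(p,\epsilon)$, where $p\ge1$ and $\epsilon=\pm1$, define the harmonic sums
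$$
S_\emptyset=1,\qquad S_{(p,\epsilon)w}(k)=\sum_{l=1}^k\frac{\epsilon^l}{l^p}S_w(l).
$$
Let $\cS$ be the set of $\cZ$-valued sequences $(a(k))_{k\ge0}$ that agree for large $k$ with a finite $\cZ$-linear combination of terms $\epsilon^kR(k)S_w(k)$, where $R\in\bbQ(k)$ has only integer poles. We recall two standard facts; compare \cite{Ver,MUW}.

First, $\cS$ is a ring that is closed under shifts and partial summation. For products one splits the range of summation. For partial sums one expands $R$ in partial fractions, shifts the index in the polar terms, sums the polynomial terms by parts, and uses induction on the length of $w$.

Second, each element of $\cS$ has an asymptotic expansion in the monomials $\epsilon^kk^pH_k^q$ with coefficients in $\cZ$, where $H_k=1+\dots+1/k$. Indeed, by the product rule each $S_w$ is a polynomial in $H_k$ and in convergent sums of no greater length. A convergent sum equals its limit, which lies in $\cZ$, minus a tail, and the tail is expanded by induction on the length.

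For $a\in\cS$, let $\sum^*a(k)\in\cZ$ be the constant term in the expansion of the partial sums. This functional is $\cZ$-linear, and it gives the ordinary sum of a convergent series.

\begin{lemma}\label{lK}
For $a\in\cS$, $m\ge1$ and $j\in\bbZ$ put
$$
K_ma(j)=\mathop{{\sum}^*}_{k\ge0,\ k\ne-j}\frac{a(k)}{(k+j)^m}.
$$
Then the sequences $K_ma(j)$ and $K_ma(-j)$, $j\ge0$, belong to $\cS$.
\end{lemma}

\begin{proof}
This is clear for finitely supported $a$. So let $a(k)=\epsilon^kR(k)S_w(k)$ for large $k$, and use induction on the length of $w$. For large $|j|$, partial fractions in $k$ give
$$
\frac{R(k)}{(k+j)^m}=\sum_iU_i(j)V_i(k)+\sum_{l=1}^m\frac{W_l(j)}{(k+j)^l},
$$
where $U_i,V_i,W_l$ are rational over $\bbQ$ with integer poles. The first sum contributes an element of $\cS$, also when the term $k=-j$ is omitted. The second sum reduces the claim to the case $R=1$.

For $R=1$ the terms of the series tend to zero, so we may shift the index in $\sum^*$. We get
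$$
K_ma(j)-\epsilon K_ma(j+1)=K_m\tilde a(j),\qquad \tilde a(k)=a(k)-\epsilon a(k-1),
$$
with $a(-1)=0$. The sequence $\tilde a$ involves a shorter word, or is finitely supported. The claim follows by partial summation in either direction.
\end{proof}

Call a function $f$ \emph{arithmetic} if $(f^{(m)}(j\pi))_{j\ge0}\in\cS$ for every $m\ge0$. The arithmetic functions form a $\bbQ$-algebra. It contains $b_1$, by Lemma \ref{lK} with $a(k)=(-1)^k$. Let $f\in\cA_2$ be arithmetic, and write
$$
(Tf)(z)=\Bigl(f(z)\cot z-\frac{f(j\pi)}{z-j\pi}\Bigr)-\sum_{k\ne j}\frac{f(|k|\pi)}{z-k\pi}.
$$
The Taylor coefficients of the bracket at $j\pi$ are fixed rational combinations of those of $f$. The Taylor coefficients of the sum are covered by Lemma \ref{lK} with $a(k)=f(k\pi)$. So $Tf$ is arithmetic. By \eqref{rec}, all $f_k$ and $b_k$ are arithmetic. In particular, $\mu_k\in\cZ$. \qed

\section{Appendix 2}

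We compute the first coefficients. From \eqref{defT},
$$
b_1(z)=1-\frac{2\log2}\pi z+\frac{z^2}6+O(z^3),
$$
$$
(Tf)(0)=f'(0),\qquad (Tf)'(0)=\frac{f''(0)}2-\frac{f(0)}3+2\sum_{k\ge1}\frac{f(k\pi)}{(k\pi)^2}.
$$
The recursion gives $f_2=b_1^2/2$, $f_3=b_1b_2$ and $f_4=b_1b_3+(b_2^2+f_2^2)/2$. Hence $f_2(0)=1/2$ and $f_3(0)=b_1'(0)$.

For $f_4(0)$ put $r_k=\int_0^1t^k\,dt/(1+t)$. Then $b_1(k\pi)/k=r_{k-1}-r_k$ and $r_{k-1}+r_k=1/k$. With the classical sum $\sum_{k\ge0}r_k^2=\log2$ we find
$$
\sum_{k\ge1}\frac{b_1(k\pi)^2}{k^2}=4\log2-2\log^22-\frac{\pi^2}6 .
$$
This yields \eqref{first}, and with it the values of $a_1$ and $a_2$.

The following values are numerical approximations. They are not used in the proofs.
$$
\begin{array}{c|ccccc}
m&0&1&2&3&4\\ \hline
\mu_m&1&0.883&1.063&1.486&2.27\\
a_m&&0.883&0.322&0.727&0.42\\
\beta_m&0.5&0.226&0.325&0.268&0.290
\end{array}
$$

\end{document}
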